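\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\ch}{ch}

\begin{document}
\title[Rational rays and rational curves]{Rational rays and rational curves on Calabi--Yau manifolds of higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract:} {\it Let $X$ be a complex projective manifold of dimension $n\geq 4$ with trivial canonical bundle, Picard number $\rho\geq2$ and a non-zero Chern number. Suppose that the form $D\mapsto D^n$ is not proportional to a power of a quadratic form. We show that $X$ has a non-zero nef integral class which is not ample, and that the nef cone is rational if $\rho=2$. We also show that $X$ contains a rational curve if $n=4$, or if the form has no repeated factor.}

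\section{Introduction}
This paper is concerned with the existence of rational points on the boundary of the nef cone of a Calabi--Yau manifold. Every non-trivial contraction gives such a point, and the usual criteria for the existence of rational curves start from one. The difficulty is that the boundary may lie in the hypersurface $D^n=0$, which has no evident reason to contain a rational point.

By a {\it Calabi--Yau manifold} we mean a connected complex projective manifold $X$ with trivial canonical bundle. Its dimension is denoted by $n$, and we assume throughout that $n\geq4$. We write $\rho$ for the Picard number and $\Phi(D)=D^n$ for the intersection form on the real N\'eron--Severi space. We say that $\Phi$ is of {\it Fujiki type} if $n$ is even and $\Phi=c\,q^{n/2}$ for a constant $c$ and a rational quadratic form $q$. This is so for hyperk\"ahler manifolds. We shall assume that some Chern number of $X$ is non-zero. This is automatic if $X$ is hyperk\"ahler, or has holonomy $SU(n)$ with $n$ even, or is a fourfold with finite fundamental group, because $\chi(\mathcal O_X)>0$ in these cases.

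For threefolds, Wilson \cite{w} and Heath-Brown and Wilson \cite{hw} obtained rational curves from the arithmetic of cubic forms when $\rho>19$ and $\rho>13$ respectively. The criteria of \cite{df,ls} for threefolds, and those of \cite{k15,dfm} in higher dimension, take a rational boundary class or a fibration as given. For $\rho=2$, Oguiso \cite{o} proved, in the simply connected case, that the automorphism group is finite unless $\Phi$ is of Fujiki type. Morrison's cone conjecture \cite{mo} then predicts that the nef cone is rational. Lazi\'c and Peternell \cite{lp} treated the cone conjecture for $\rho=2$ in the opposite situation, where the group is infinite.

Our results are as follows. The first confirms the prediction just mentioned whenever a Chern number is non-zero.

\begin{theorem}\label{two}
Let $X$ be a Calabi--Yau manifold with a non-zero Chern number and $\rho=2$. If $\Phi$ is not of Fujiki type, then both boundary rays of the nef cone are rational.
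\end{theorem}

\begin{theorem}\label{boundary}
Let $X$ be a Calabi--Yau manifold with a non-zero Chern number and $\rho\geq2$. Suppose that every non-zero nef integral class is ample. Then $\Phi=c\,q^{n/2}$ with $q$ anisotropic over $\Q$, and $\rho\leq4$. In particular, a non-zero nef integral class which is not ample exists if $n$ is odd or $\rho\geq5$.
\end{theorem}

\begin{theorem}\label{curves}
Let $X$ be a Calabi--Yau manifold with a non-zero Chern number and $\rho\geq2$. Then $X$ contains a rational curve, unless $\Phi$ is divisible by the square of a square-free form of degree at least $2$. In particular, a Calabi--Yau fourfold with finite fundamental group and $\rho\geq2$ contains a rational curve if its quartic form is not a constant multiple of a perfect square.
\end{theorem}

The proofs have a loose parallel in the work of Sankaran and Sarkar \cite{ss} on maps between Grassmann manifolds. They compare the top power of a class $\omega\in H^2$ with the Lefschetz pairing $(\cdot,\cdot)_\omega$ on $H^4$, whose signs are dictated by Hodge theory. The two quantities scale with different weights, and they are compatible only if a certain integer is a perfect square. We compare $A^n$ with $(c_2,A^2)_A=c_2\cdot A^{n-2}$ as $A$ runs through the continued fraction approximations to an irrational nef ray. Here compatibility forces either a fibration or that $\Phi$ be a perfect power on the plane in question.

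The pairing can be computed on a Grassmann manifold, whereas we have to estimate it. The main new step is the lower bound in Proposition \ref{lower}. It deals with the classes $x$ satisfying $c_2\cdot x^{n-2}=0$, which the Riemann--Roch arguments of \cite{w,k15} do not reach. It rests on Proposition \ref{ci}, a version for real classes of Kawamata's theorem \cite{ka} on fibres of excess dimension. We use subadjunction there in the manner of Takayama \cite{ta}. The partial vanishing (5) below follows K\"uronya \cite{ku}. The chain argument in Proposition \ref{fibre} is the one used by Campana, Nadel and Koll\'ar--Miyaoka--Mori to bound Fano manifolds.

Theorem \ref{curves} is a contribution to the following well-known conjecture (see \cite{dfm}).

\medskip\noindent
{\bf Conjecture:} Every Calabi--Yau manifold with finite fundamental group contains a rational curve.
\medskip

We do not prove it in full. For fourfolds, the cases left are $\rho=1$ and forms of Fujiki type. None of our theorems applies when all Chern numbers vanish.

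The known results that we need are collected in \S2. The estimates are proved in \S3, and the three theorems are deduced from them in \S4.

\section{Positivity on Calabi--Yau manifolds}
Let $X$ be a Calabi--Yau manifold, with cotangent bundle $\Omega$ and tangent bundle $T$. Fix a very ample divisor $H$. Subvarieties are closed, irreducible and of positive dimension. We write $f\asymp g$ if $f/g$ stays between two positive constants. Our general reference is \cite{laz}.

\medskip\noindent
{\bf The second Chern class}\\
Call a divisor $A$ {\it adapted} if it is very ample and $\Omega(A)$ and $T(A)$ are globally generated. By \cite{de} there is an integer $m$, depending only on $n$, such that $mD$ is very ample for every ample divisor $D$. Then $\Omega(2mD)$ is globally generated. Since $T\cong\Lambda^{n-1}\Omega$, the divisor $m_0D$ is adapted, where $m_0=2(n-1)m$.

Put $\sigma(A)=c_2(X)\cdot A^{n-2}$. By Yau's theorem, $\Omega$ is slope semistable for every polarization, and $\sigma(A)\geq0$ for ample $A$. A globally generated bundle satisfies $(c_1^2-c_2)\cdot A^{n-2}\geq0$. Applying this to $\Omega(A)$ gives
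\[0\leq\sigma(A)\leq n^2A^n\quad\text{for $A$ adapted}.\tag{1}\]

\noindent
{\bf Defects}\\
Let $x$ be a nef real class and $V$ a subvariety of dimension $d$. The {\it defect} $e(V)$ is $d$ minus the numerical dimension of $x|_V$. Thus $x^{d-j}H^jV>0$ exactly when $j\geq e(V)$, and
\[(x+sH)^d\cdot V\asymp s^{e(V)}\quad\text{as }s\to0^+.\]
We call $e(X)$ the defect of $x$. Choose ample $\Q$-divisors $L_\ell$, $\ell\geq1$, such that $L_\ell-(x+3^{-\ell}H)$ and $(x+2\cdot3^{-\ell}H)-L_\ell$ are nef. Then $L_\ell\to x$, each $L_\ell-L_{\ell+1}$ is ample, and $L_\ell^d\cdot V\asymp3^{-\ell e(V)}$.

\smallskip
(a) A nef real class on a projective manifold is ample if and only if every subvariety has defect zero \cite[2.3.18]{laz}. If the class is big, its augmented base locus is the union of the subvarieties of positive defect, and each component of this locus has positive defect \cite[\S5]{elmnp}.

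\medskip\noindent
{\bf Local positivity}\\
Let $L$ be an ample $\Q$-divisor on a projective variety $V$ of dimension $d$, and let $p\in V$ be very general. Denote by $\Bs(L,t)$ the common zero locus of all sections of the multiples $mL$ which vanish at $p$ to order greater than $mt$. The successive minima $\epsilon_1\geq\dots\geq\epsilon_d$ of $L$ are
\[\epsilon_j(L)=\inf\{t\geq0:\operatorname{codim}_p\Bs(L,t)<j\}.\]

(b) One has $L^d\leq d!\,\epsilon_1(L)\cdots\epsilon_d(L)$ \cite{ai}.

\smallskip
(c) If $L^r\cdot W\geq(d\alpha)^r$ for every subvariety $W$ through a very general point of $V$, where $r=\dim W$, then the Seshadri constant of $L$ at a very general point is at least $\alpha$ \cite[Theorem 3.1]{ekl}.

\medskip\noindent
{\bf Subadjunction and families of curves}

(d) Let $B$ be an effective $\Q$-divisor on a projective manifold $Z$. Let $W$ be a log canonical centre of $(Z,B)$, the pair being log canonical at the generic point of $W$. For any ample $\Q$-divisor $G$ there is an effective $\Q$-divisor $\Delta$ on the normalization $\widetilde W$ with $K_{\widetilde W}+\Delta\sim_\Q(K_Z+B+G)|_{\widetilde W}$. This is Kawamata's subadjunction combined with tie breaking \cite[\S\S8.6--8.7]{k07}.

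\smallskip
(e) Let $V$ be a projective variety which is smooth along a curve $\Gamma$ with $K_V\cdot\Gamma<0$. For any nef real class $M$ there is a rational curve $C\subset V$ with $M\cdot C\leq2\dim V\,(M\cdot\Gamma)/(-K_V\cdot\Gamma)$. This is due to Miyaoka and Mori \cite[II.5.8]{k96}.

\smallskip
(f) Given a proper family of connected curves covering $X$, there are a dense open set $X^0\subset X$ and a proper morphism $X^0\to B^0$ whose fibres are the equivalence classes for chains of members of the family. Two points of a fibre are joined by a chain of at most $2^n$ members \cite[IV.4.16]{k96}.

\smallskip
By an {\it almost holomorphic fibration} we mean a proper surjective morphism with connected fibres defined on a dense open subset of $X$. Its general fibre is smooth with trivial normal bundle, and so has trivial canonical bundle.

\section{Nef classes and the second Chern class}
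We fix a non-zero nef real class $x$, and first study how defects behave under hypersurface sections.

\begin{lemma}\label{countable}
Let $e\geq1$, let $V$ be a subvariety with $e(V)\leq e$, and let $p\in V$ be very general. There is a countable set $\mathcal W$ of subvarieties such that every subvariety $V'\subset V$ through $p$ with $e(V')\geq e$ contains a member of $\mathcal W$.
\end{lemma}

\begin{proof}
Let $d=\dim V$ and restrict the $L_\ell$ to $V$. Each $\epsilon_j(L_\ell)$ is non-increasing in $\ell$. Let $a$ be the number of indices $j$ for which the limit is positive, and take $t>0$ smaller than all the positive limits. Then $\dim_p\Bs(L_\ell,t)\leq d-a$ for all $\ell$. If $a<d$, let $\mathcal W$ consist of the $(d-a)$-dimensional components through $p$ of these loci. If $a=d$, let $\mathcal W$ be empty.

Suppose that $V'\ni p$ has dimension $d'$ and contains no member of $\mathcal W$. We cut $V'$ successively by $d'$ effective divisors $\Q$-linearly equivalent to $L_\ell$, discarding at each step the components which miss $p$. Let $r\geq1$ be the dimension of the current cycle. If $r\geq d-a$, none of its components lies in $\Bs(L_\ell,t)$, so we can cut it properly by a divisor of multiplicity greater than $t$ at $p$. If $r<d-a$, we can do so with multiplicity greater than $\epsilon_{d-r+1}(L_\ell)/2$, by the definition of the minima; here $d-r+1\geq a+2$.

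The number $L_\ell^{d'}\cdot V'$ is at least the product of these multiplicities. If $a=d$, it is bounded below, and $e(V')=0$. If $a<d$, then, since the minima are bounded above, (b) gives
\[L_\ell^{d'}\cdot V'\ \geq\ c\prod_{j\geq a+2}\epsilon_j(L_\ell)\ \geq\ \frac{c'\,3^{-\ell e}}{\epsilon_{a+1}(L_\ell)}\]
with $c,c'>0$ independent of $\ell$. As $\epsilon_{a+1}(L_\ell)\to0$, we get $e(V')<e$.
\end{proof}

\begin{lemma}\label{section}
Let $Z\subset X$ be a subvariety and let $S\in|nH|$ be very general. Every subvariety $V\subset Z\cap S$ of positive defect lies in a subvariety $V^*\subset Z$ with $e(V^*)>e(V)$.
\end{lemma}

\begin{proof}
Put $\Pi=|nH|$. The pairs $(V,S)$ with $V\subset Z\cap S$ fall into countably many flat families $(V_b,S_b)_{b\in B}$ with $B$ irreducible. The defect is constant in each family. A very general $S$ occurs only in families which dominate $\Pi$. Take such a family, with defect $e\geq1$, and let $V^*$ be the closure of the union of the $V_b$.

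The set of pairs $(p,S_b)$ with $p\in V_b$ is irreducible and dominates both $V^*$ and $\Pi$. Its fibre over a general $p\in V^*$ therefore has codimension at most $n$ in $\Pi$. Suppose that $e(V^*)\leq e$ and take $p$ very general. By Lemma \ref{countable}, every member of this fibre contains one of countably many curves. But $|nH|$ separates any $n+1$ points, so containing a given curve is a condition of codimension at least $n+1$. This is a contradiction.
\end{proof}

\begin{proposition}\label{ci}
Suppose that $x$ has defect $k\geq0$ and is positive on every rational curve. Then $x$ is ample on some smooth complete intersection of $k$ members of $|nH|$. For $k=0$ this means that $x$ is ample.
\end{proposition}

\begin{proof}
Let $e$ be the largest defect of a subvariety of $X$. Among the subvarieties of defect $e$, choose $V$ of largest dimension $d$. Take successively very general $S_1,S_2,\ldots\in|nH|$, and put $Z_r=S_1\cap\dots\cap S_r$. By Lemma \ref{section}, any subvariety $W\subset Z_r$ of positive defect begins a chain
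\[W\subsetneq V_1\subsetneq\dots\subsetneq V_r\quad\text{with }e(V_r)\geq r+1.\tag{2}\]
If $e=k$, there is no such $W$ in $Z_k$, and we conclude by (a).

Suppose that $e>k$. Put $Z=Z_{e-1}$ and $W=V\cap Z$. The class $x|_Z$ is big. By Bertini's theorem $W$ is irreducible of dimension $w=d-e+1\geq1$, and its defect is $1$. By (a), (2) and the choice of $V$, every component of the augmented base locus of $x|_Z$ has dimension at most $w$. So $W$ is a component.

This locus is the stable base locus of $x|_Z-\alpha$, for any small ample class $\alpha$ such that $x|_Z-\alpha$ is rational. Take the base ideal of a sufficiently divisible multiple, and its log canonical threshold at the generic point of $W$. A weighted sum of general members of the linear system gives $B\equiv c(x|_Z-\alpha)$, $c>0$, to which (d) applies. Taking $G$ small in (d), we find
\[K_{\widetilde W}+\Delta\equiv(K_Z+cx-\alpha')|_{\widetilde W},\qquad\Delta\geq0,\quad\alpha'\text{ ample}.\]
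As the $S_j$ are general, $\widetilde W$ is the complete intersection which they cut out on the normalization $\widetilde V$. Since $K_Z=\sum S_j|_Z$, adjunction shows that $K_{\widetilde V}=K_{\widetilde W}-K_Z$ along the smooth locus of $\widetilde W$. The variety $\widetilde V$ is smooth along this locus.

Let $\Gamma_\ell\subset\widetilde W$ be a general complete intersection curve for a multiple of $L_\ell$. It lies in the smooth locus and is not contained in $\Delta$. Rescale its class to $L_\ell^{w-1}\cdot\widetilde W$. Since $e(W)=1$, as $\ell\to\infty$ we have $x\cdot\Gamma_\ell\to0$ and
\[-K_{\widetilde V}\cdot\Gamma_\ell\ \geq\ (\alpha'-cx)\cdot\Gamma_\ell\ \longrightarrow\ \alpha'x^{w-1}W>0.\]
Also $H\cdot\Gamma_\ell$ is bounded. For each positive integer $N$, apply (e) with $M=H+Nx$ and $\ell$ large. We get a rational curve $C_N\subset X$ with $(H+Nx)\cdot C_N$ bounded independently of $N$. These curves have only finitely many numerical classes, so $x\cdot C_N=0$ for large $N$. This contradicts the hypothesis.
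\end{proof}

We can now bound $\sigma$ from below.

\begin{proposition}\label{lower}
Suppose that $X$ has a non-zero Chern number, that $x$ is positive on every rational curve, and that its defect $k$ satisfies $1\leq k\leq n/2$. Let $A_i$ be adapted divisors and $R_i$ positive numbers with $A_i/R_i\to x$. Then there is $c>0$ such that
\[\sigma(A_i)\geq c\,R_i^{\,n-2k}\quad\text{for all large }i.\]
\end{proposition}

\begin{proof}
{\it Step 1: a sequence of bundles.} For positive integers $a_1,\dots,a_n$ put
\[\F_m=S^{ma_1}\Omega\otimes\dots\otimes S^{ma_n}\Omega,\qquad r_m=\operatorname{rank}\F_m.\]
Let $s_j$ be the $j$-th complete symmetric function of the Chern roots of $\Omega$. Averaging over the simplex of weights gives
\[\frac{\ch_j(S^m\Omega)}{\operatorname{rank}S^m\Omega}=\frac{(n-1)!}{(n-1+j)!}\,s_j\,m^j+O(m^{j-1}).\]
By Riemann--Roch, $\chi(\F_m)/(r_mm^n)$ tends to a polynomial in the $a_j$. Its coefficients are positive multiples of the numbers $s_{j_1}\cdots s_{j_n}$ with $\sum j_l=n$, and these span all Chern numbers. So we can fix the $a_j$ such that
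\[\lambda:=\lim_{m\to\infty}\frac{|\chi(\F_m)|}{r_mm^n}>0.\tag{3}\]
Put $a=\sum a_j$. We have $c_1(\F_m)=0$ and $c_2(\F_m)=r_m(\gamma m^2+O(m))c_2(X)$, where $\gamma=\sum a_j^2/(n(n+1))$.

Let $P\to X$ be the fibre product of $n$ copies of $\mathbb P(\Omega)$. Then $\F_m$ is the direct image of $\mathcal O_P(m\xi)$ for a relatively ample divisor $\xi$. Let $Z=S_1\cap\dots\cap S_k$ be given by Proposition \ref{ci}. Fix $\tau>0$ such that $\xi+\tau x$ is ample on $P|_Z$.

Now fix $i$ so large that $\xi+\tau A/R$ is ample on $P|_Z$, where $A=A_i$ and $R=R_i$. Note that $\xi+2aA$ is ample on $P$, because $A$ is adapted. Choose a flag $X=Y_n\supset\dots\supset Y_1$ with $\dim Y_d=d$, cut out by general members of $|bA|$. Take $b$ so large that $\Omega|_{Y_1}$ is semistable \cite[Chapter 7]{hl}. Then $\F_m$ and its dual are semistable of degree zero on $Y_1$. For $u\in b\Z$ write
\[h^j_d(u)=\dim H^j(Y_d,\F_m(uA)).\]
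Below, $m\to\infty$, and error terms may depend on $i$ and $b$.

\smallskip
{\it Step 2: vanishing.} For large $m$ we have
\begin{align*}
h^j_d(u)&=0\quad\text{if }j>0,\ u\geq2am,\quad\text{or if }j<d,\ u\leq-2am;\tag{4}\\
h^j_d(u)&=0\quad\text{if }j>k,\ u\geq\tfrac{\tau m}R,\quad\text{or if }j<d-k,\ u\leq-\tfrac{\tau m}R.\tag{5}
\end{align*}
The first half of (4) is Fujita's vanishing theorem \cite[1.4.35]{laz} on $P|_{Y_d}$. For the first half of (5), the same theorem shows that $\F_m(uA+vH)$ has no higher cohomology on $Y_d\cap Z$, for all $u\geq\tau m/R$ and $v\geq0$. Now remove the $S_l$ one at a time. Suppose that these bundles have no cohomology above degree $q$ on $Y\cap S_l$. Then multiplication by the equation of $S_l$ is injective on their cohomology on $Y$ above degree $q+1$. That cohomology therefore vanishes, by Serre's theorem. After $k$ steps we obtain the assertion.

The second halves follow by Serre duality, on applying the same argument to $T$. For this we choose $\tau$ and $i$ large enough to serve for $T$ as well as for $\Omega$.

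\smallskip
{\it Step 3: the surface.} A semistable bundle of rank $r$ and slope $\mu$ on a curve has no sections if $\mu<0$, and at most $r(\mu+1)$ independent sections if $\mu\geq0$. Summing the inequalities $h^0_2(v)\leq h^0_2(v-b)+h^0_1(v)$, we find that $h^0_2(u)=0$ for $u<0$ and
\[h^0_2(u)\leq\tfrac12r_mu^2A^2Y_2+O(r_mm)\quad\text{for }0\leq u\leq2am.\]
Together with the dual estimate, this gives
\[h^0_2(u)+h^2_2(u)\leq\tfrac12r_mu^2A^2Y_2+O(r_mm)\quad\text{for }|u|\leq2am.\]
In this range the Euler characteristic is $\frac12r_mu^2A^2Y_2-c_2(\F_m)Y_2+O(r_mm)$. Subtracting, and using (4) outside the range, we obtain for all $u$
\[h^1_2(u)\leq\gamma\,b^{n-2}\sigma(A)\,r_mm^2+O(r_mm).\tag{6}\]

{\it Step 4: induction on the dimension.} The restriction sequences give
\[h^j_d(u)\leq h^j_d(u+b)+h^{j-1}_{d-1}(u+b),\qquad h^j_d(u)\leq h^j_d(u-b)+h^j_{d-1}(u).\tag{7}\]
Let $U_m$ be the least multiple of $b$ which is at least $\tau m/R$. Define
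\[\beta_d=\limsup_{m\to\infty}\ \max_{0<j<d}\ \max_u\ \frac{h^j_d(u)}{r_mm^d},\]
where $u\in b\Z$ is unrestricted if $d\leq2k$, and $|u|\leq U_m$ if $d>2k$.

Let $3\leq d\leq2k$. Iterate the first inequality of (7) if $j\geq2$, and the second if $j=1$, until (4) applies. Only degrees strictly between $0$ and $d-1$ occur on $Y_{d-1}$. Hence $\beta_d\leq(4a/b)\beta_{d-1}$.

Let $d>2k$. Every $j$ now satisfies $j>k$ or $j<d-k$. Iterate the first inequality up to $U_m$ in the former case, and the second down to $-U_m$ in the latter. Then (5) applies. Since $k\geq1$, again only degrees strictly between $0$ and $d-1$ occur on $Y_{d-1}$. Hence $\beta_d\leq(2\tau/(Rb))\beta_{d-1}$.

Starting from (6), the powers of $b$ cancel and we get
\[\beta_n\leq\gamma\,(4a)^{2k-2}(2\tau/R)^{n-2k}\sigma(A).\]
Restriction to $Y_1$ and duality show that $h^0_n(0)$ and $h^n_n(0)$ are at most $r_m$. So (3) gives $\lambda\leq(n-1)\beta_n$. As $\lambda,\gamma,a,\tau$ do not depend on $i$, the proposition follows.
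\end{proof}

On the other hand, $\sigma(A)$ can be comparable with a large volume $A^n$ only in the presence of a fibration.

\begin{proposition}\label{fibre}
Let $A_i$ be adapted divisors with $\sigma(A_i)\geq cA_i^n$ for some $c>0$. Then there are almost holomorphic fibrations of $X$, with general fibres $F_i$ of dimension $d_i\geq1$, such that the numbers $A_i^{d_i}\cdot F_i$ are bounded. The case $F_i=X$ is allowed.
\end{proposition}

\begin{proof}
Let $\varepsilon_i$ be the Seshadri constant of $A_i$ at a very general point. We first show that the $\varepsilon_i$ are bounded.

Use local coordinates at that point and the graded lexicographic order to form the Newton--Okounkov body $\Delta$ of $A_i$ \cite{kk}. It is convex of volume $A_i^n/n!$, and $t\Delta$ contains at least $h^0(tA_i)$ lattice points for each integer $t\geq1$. The description of $\varepsilon_i$ by separation of jets shows that $\Delta$ contains $\varepsilon_i$ times the standard simplex. Thus $t\Delta+[0,1]^n\subset(t+n/\varepsilon_i)\Delta$. Comparing volumes and using Kodaira vanishing, we get
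\[0\leq p_i(t):=\frac{n!\,\chi(tA_i)}{A_i^n}\leq(t+n/\varepsilon_i)^n\qquad(t=1,2,\dots).\]
If $\varepsilon_i\to\infty$ along a subsequence, then a further subsequence of the polynomials $p_i$ converges to a polynomial $p$ with $p(t)\leq t^n$ for all these $t$. This is impossible for large $t$, because
\[p_i(t)=t^n+\frac{n(n-1)}{12}\,\frac{\sigma(A_i)}{A_i^n}\,t^{n-2}+\cdots.\]

By (c), $X$ is therefore covered by subvarieties whose $A_i$-degree is at most some integer $B$ independent of $i$. Cutting them by members of $|A_i|$ gives a covering family of curves of degree at most $B$. Apply (f) to its closure in the Chow variety. We obtain a fibration whose general fibre $F=F_i$ has dimension $d\geq1$. Any two points of $F$ are joined in $F$ by a chain of at most $N=2^nB$ irreducible curves, each of degree at most $B$.

Write $A=A_i$. The bundle $\Omega_F(A)$ is globally generated and $K_F$ is trivial, so $T_F(nA)$ is globally generated. Let $f$ be a non-zero section of $tA|_F$, and let $C\subset F$ be a curve of degree at most $B$. Suppose that $f$ has multiplicity $\mu$ at a point $p\in C$, and $\mu'$ at a general point of $C$. The derivatives of order $\mu'$ define a non-zero section of $S^{\mu'}\Omega_F(tA)$ on the normalization of $C$. It vanishes to order at least $\mu-\mu'$ at a point over $p$. Pairing it with a general section of $S^{\mu'}T_F(n\mu'A)$ gives $\mu-\mu'\leq(t+n\mu')B$. Hence
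\[\mu+t\leq(1+nB)(\mu'+t).\]
Apply this along a chain ending at a point where $f\neq0$. It shows that $f$ has multiplicity at most $(1+nB)^Nt$ at every point. Counting jets as $t\to\infty$, we conclude that $A^d\cdot F\leq(1+nB)^{Nd}$.
\end{proof}

\section{Proofs of the theorems}
A {\it rational plane} will mean a two-dimensional rational subspace of the N\'eron--Severi space which contains $H$. The boundary points of the nef cone which lie in rational planes are dense in the boundary. The defect of such a point is its multiplicity as a root of the restriction of $\Phi$ to the plane. From now on $X$ has a non-zero Chern number.

\begin{proposition}\label{ray}
Let $x$ span an irrational ray on the boundary of the nef cone and lie in a rational plane. Then its defect $k$ satisfies $1\leq k\leq n/2$. Moreover, there are almost holomorphic fibrations with general fibres $F_i$ of dimension $d_i$ such that
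\[1\leq d_i\leq2k\qquad\text{and}\qquad x^{d_i}\cdot F_i\to0.\]
\end{proposition}

\begin{proof}
After scaling, $x=G-\theta H$ with $G$ integral and $\theta$ irrational. So $x$ is positive on every curve. It is not ample, and Proposition \ref{ci} gives $k\geq1$.

Infinitely many convergents $p/q$ of $\theta$ satisfy $0<q\theta-p<1/q$. The divisors $m_0(qG-pH)$ form a sequence of adapted divisors
\[A_i=R_ix+\delta_iH,\qquad R_i\to\infty,\qquad0<R_i\delta_i\leq m_0^2.\]
Thus $A_i^n\asymp R_i^{n-2k}(R_i\delta_i)^k$. Since $A_i^n\geq1$, we must have $2k\leq n$. Proposition \ref{lower} and (1) now show that
\[\sigma(A_i)\asymp A_i^n\asymp R_i^{n-2k},\qquad R_i\delta_i\asymp1.\]
Proposition \ref{fibre} supplies fibres $F_i$ with $A_i^{d_i}F_i$ bounded. As $R_i^{d_i}x^{d_i}F_i\leq A_i^{d_i}F_i$, we get $x^{d_i}F_i\to0$.

Suppose that $d=d_i>2k$. Let $Z$ be as in Proposition \ref{ci}, and fix $\eta>0$ such that $x-\eta H$ is ample on $Z$. The general fibre $F_i$ meets $Z$ properly, so $x^{d-k}H^kF_i\geq\eta^{d-k}H^dF_i\geq\eta^{d-k}$. Therefore
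\[A_i^d\cdot F_i\ \geq\ \eta^{d-k}R_i^{\,d-2k}(R_i\delta_i)^k.\]
This can hold for only finitely many $i$, which we discard.
\end{proof}

\noindent
{\it Proof of Theorem \ref{two}.} Suppose that $x$ spans an irrational boundary ray, and apply Proposition \ref{ray}. If $2k=n$, then $x$ and a Galois conjugate of it are both roots of multiplicity $n/2$ of the binary form $\Phi$. So $\Phi$ is of Fujiki type, contrary to the hypothesis.

If $2k<n$, the fibrations have bases of positive dimension. Let $M_i$ be the closure of the preimage of a non-zero effective divisor on the base. It is a non-zero effective divisor which misses the general fibre $F_i$, so it lies on the boundary of the pseudoeffective cone. This cone has only two boundary rays. Passing to a subsequence, we find one non-zero rational class $M$ which is numerically trivial on all the $F_i$. Write $x=\alpha M+\beta H$. Then $\beta\neq0$, since the ray of $x$ is irrational. Hence $|x^{d_i}F_i|\geq|\beta|^{d_i}$, which contradicts $x^{d_i}F_i\to0$. \hfill$\Box$

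\medskip\noindent
{\it Proof of Theorem \ref{boundary}.} By hypothesis every boundary ray is irrational. Proposition \ref{ray} and density show that $\Phi$ vanishes on the whole boundary of the nef cone. It follows that every big class is ample: otherwise the segment joining it to $H$ would contain a nef and big boundary point. Thus every effective divisor is nef.

Let $x\neq0$ be a boundary point in a rational plane, with defect $k$. If $2k<n$, the divisor $M_i$ of the preceding proof would be non-zero, nef and not ample. So $2k=n$. The restriction of $\Phi$ to every rational plane therefore has exactly two roots, each of multiplicity $n/2$. A general line through the point $[H]$ is transverse to the reduced hypersurface $\Phi=0$. Hence $\Phi=c\,q^{n/2}$ with $q$ a rational quadratic form. We may suppose that $q(H)>0$, and then $c>0$.

The classes $\alpha$ with $H^{n-1}\alpha=0$ are those which are $q$-orthogonal to $H$. Expanding $\Phi(H+t\alpha)$ to second order shows that, for these classes, $H^{n-2}\alpha^2$ is a fixed positive multiple of $q(\alpha)$. By the Hodge--Riemann relations, $q$ has signature $(1,\rho-1)$. As $q$ vanishes on the boundary of the nef cone, that cone is one half of $\{q\geq0\}$. Any non-trivial rational zero of $q$ would therefore give a rational boundary ray. So $q$ is anisotropic, and Meyer's theorem gives $\rho\leq4$. \hfill$\Box$

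\medskip
For the last theorem we need rational curves on fibred manifolds. For elliptic fibrations of manifolds with finite fundamental group, compare \cite{dfm}. We use the standard device of fibrewise multiplication.

\begin{lemma}\label{small}
If $X$ has an almost holomorphic fibration whose general fibre has dimension $1$ or $2$, then $X$ contains a rational curve.
\end{lemma}

\begin{proof}
The general fibre is a K3 surface or an abelian variety. A projective K3 surface contains a rational curve \cite{mm}. In the other case the generic fibre is a torsor, of some finite order $N$, under an abelian variety. Multiplication by $N+1$ induces a dominant rational self-map of $X$ of degree greater than $1$. If $X$ contains no rational curve, this map is a morphism. It is \'etale because $K_X$ is trivial. Then all Chern numbers vanish, a contradiction.
\end{proof}

\noindent
{\it Proof of Theorem \ref{curves}.} Suppose that $X$ contains no rational curve. By Proposition \ref{ci}, $\Phi$ vanishes on the boundary of the nef cone.

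We claim that no boundary point $x$ has defect $1$. The condition $x^{n-1}H>0$ is open, so we may suppose that $x$ lies in a rational plane. If its ray is irrational, Proposition \ref{ray} and Lemma \ref{small} give a rational curve. Otherwise we may take $x$ integral. Proposition \ref{lower}, applied to $A_i=m_0(ix+H)$ and $R_i=m_0i$, yields $c_2\cdot x^{n-2}>0$. By \cite[Corollary 11]{k15}, a nef divisor of defect $1$ with this property defines an elliptic fibration. Lemma \ref{small} again gives a rational curve. This proves the claim.

So $x^{n-1}H=0$ at every boundary point. Since $x^{n-1}$ is a pseudoeffective curve class, it is numerically zero; that is, the differential of $\Phi$ vanishes at $x$. Let $G$ be the product of the distinct repeated irreducible factors of $\Phi$. The critical locus of $\Phi$ is the union of $\{G=0\}$ and an algebraic set of codimension at least $2$. The boundary of the nef cone is a topological hypersurface, so $G$ vanishes on all of it. This boundary does not lie in a hyperplane, because the cone has non-empty interior and contains no line. Hence $\deg G\geq2$, and $G^2$ divides $\Phi$.

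If $n=4$, this says that $\Phi$ is proportional to $G^2$. If moreover the fundamental group is finite, then $\chi(\mathcal O_X)>0$ by the Beauville--Bogomolov decomposition, so the hypothesis on Chern numbers holds. \hfill$\Box$

\begin{remark}
(i) Forms of Fujiki type must be excluded in Theorem \ref{two}: there is a hyperk\"ahler fourfold with $\rho=2$ and irrational nef cone \cite{o}. I do not know whether such forms occur for $\rho\geq2$ and holonomy $SU(n)$.

(ii) The hypothesis on Chern numbers cannot simply be deleted from Theorem \ref{boundary}. Take a very general abelian variety of dimension $n$ with real multiplication by a field of degree $n$. It is simple, so all its non-zero nef integral classes are ample. But $\rho=n$, and $\Phi$ is proportional to the norm form.

(iii) The preprint \cite{oai} asserts that every nef rational class on $X$ is numerically semiample. We have not used this. Granting it, Theorem \ref{boundary} produces a non-trivial contraction when $n$ is odd and $\rho\geq2$, or when $\rho\geq5$.

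It also gives rational curves, with no condition on $\Phi$, when $n=4$ and $\rho\geq5$, or when $n=5$ and $\rho\geq2$. Indeed, suppose that there are none, and take a rational plane through a rational boundary ray. By the last proof, both boundary rays in this plane have defect at least $2$. The two defects add up to at most $5$. So both rays are rational and one of them has defect $2$. It defines a fibration by surfaces, and Lemma \ref{small} gives a contradiction.
\end{remark}

\end{document}
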